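\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Problem}[Thm]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Grad}{Grad}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\Sym}{Sym}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\TT{\mathbb{T}}
\def\Gm{\mathbb{G}_m}
\def\MM{\mathfrak{M}}
\def\OO{\mathscr{O}}
\def\BB{\mathbf{B}}
\def\bc{\mathbf{c}}
\def\bt{\mathbf{t}}
\def\ULg{U_v(\mathcal{L}\mathfrak{g})}

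\begin{document}

\title[Hall algebras of symplectic surfaces]{Hall algebras of symplectic surfaces and Drinfeld's presentation of quantum loop algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quantum loop algebra $\ULg$ is related to the Ringel--Hall algebra of a weighted projective line when the Dynkin diagram of $\mathfrak g$ is star-shaped. We give a realization of Ringel--Hall type for every symmetric Kac--Moody algebra $\mathfrak g$. The weighted projective line is replaced by a formal symplectic surface with one rational curve for each vertex. Functions on the moduli stack of sheaves are replaced by Lagrangians, and point counts by Donaldson--Thomas invariants of Lagrangian intersections. We prove Green's formula in this setting, and show that the double composition algebra is $\ULg$ modulo the radical of Drinfeld's pairing. For every diagram without multiple edges it is $\ULg$ itself. The Drinfeld generators $x^+_{i,k}$ are the line bundles on the curves.
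\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\mathfrak g$ be a Kac--Moody algebra with symmetric Cartan matrix and Dynkin diagram $\Gamma$. Its quantum loop algebra $\ULg$ is defined by the relations of Drinfeld's new realization \cite{Dr}, read for an arbitrary Cartan matrix (see \ref{subsec loop}). One gets a quantum affine algebra when $\Gamma$ is of finite type, and a quantum toroidal algebra when $\Gamma$ is affine.

\subsection{}
By the work of Ringel, Green and Xiao \cite{R,Gr,X}, the quantum group $U_v(\mathfrak g)$ is the double composition algebra of a quiver, whatever $\Gamma$ is. Its generators are objects of a category, and its relations come from counting extensions. Dou, Jiang and Xiao \cite[Problem 1.1]{DJX} asked for such an understanding of Drinfeld's presentation. We take their question in the following form.

\begin{Problem}\label{prob}
Realize $\ULg$, with its Drinfeld generators, as a double composition algebra for every $\Gamma$.
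\end{Problem}

For one vertex the answer is Kapranov's \cite{K,BK}: the category is $\Coh(\PP^1)$. Schiffmann \cite{S} used weighted projective lines to treat a half of $\ULg$ for star-shaped $\Gamma$, and obtained an isomorphism in finite and affine type. In \cite{DJX} this was extended to an epimorphism from the whole algebra; see also \cite{BS}.

The star shape excludes most graphs, among them the affine diagrams $A_n^{(1)}$ for $n\ge1$ and $D_n^{(1)}$ for $n\ge5$. For these there is no evident hereditary category to try. Indeed, over an algebraically closed field, a connected hereditary category with a tilting object is derived equivalent to a quiver or to a weighted projective line \cite{Ha}.

\subsection{}
We solve Problem \ref{prob} by extending the Ringel--Hall construction to a category of dimension two. Take one projective line $C_i$ for each vertex, glue these lines according to $\Gamma$, and thicken the result to a formal symplectic surface $S$ over $\CC$. The moduli stack $\MM$ of sheaves on $S$ is symplectic.

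We define a Hall algebra $\mathbf H(S)$ spanned by Lagrangians in $\MM$. The product of two Lagrangians is the stack of extensions between them. The role of Green's form is played by the Donaldson--Thomas invariant of a Lagrangian intersection. As in motivic Hall algebras, $v^2$ is the class of the affine line. On a single curve the product is Ringel's (Corollary \ref{cor cut}).

Our first result (Theorem \ref{thm double}) holds for every $\Gamma$. The double composition algebra $\mathbf{DC}(S)$ is the quotient of $\ULg$ by the radical of Drinfeld's pairing. If $\Gamma$ has no multiple edges, then
$$\ULg\simeq\mathbf{DC}(S).$$
The generator $x^+_{i,k}$ is the class $u_{i,k}$ of the line bundle $\OO_{C_i}(k)$, for every vertex $i$.

Our second result (Theorem \ref{thm half}) concerns graphs without multiple edges. It says that the $u_{i,k}$ generate a copy of the Drinfeld half inside $\mathbf H(S)$ itself. The proof explains the shape of the relations. For adjacent $i$ and $j$, the two sides of
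$$u_{i,k+1}u_{j,l}-v^{-1}u_{j,l}u_{i,k+1}=v^{-1}u_{i,k}u_{j,l+1}-u_{j,l+1}u_{i,k}$$
are, up to the same sign, the class of the line bundle of bidegree $(k+1,l+1)$ on $C_i\cup C_j$.

\subsection{}
The proofs rest on two known results. One is the integral identity, which goes back to Kontsevich and Soibelman \cite{KS} and is proved for stacks in \cite{KPS,De}. We use it in place of the vanishing of $\Ext^2$. The other is Negu\c t's description of the radical of Drinfeld's pairing \cite{N}.

Several earlier ideas lie behind the construction. Lusztig \cite{Lu} realized $U(\mathfrak n)$, at $v=1$, on a Lagrangian variety of modules over a preprojective algebra. Our Lemma \ref{lem edge} is a quantum analogue of the simplest case of the multiplication formula of \cite{GLS}. Configurations of curves in a surface were linked with quantum toroidal algebras through Hecke operators in \cite{GKV}, and with Yangians through cohomological Hall algebras in \cite{DPSSV}. Vanishing cycles were proposed as a Floer cohomology of complex Lagrangians in \cite{BBDJS}.

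Quantum loop algebras of general graphs also arise as $K$-theoretic Hall algebras \cite{VV,N}. That construction is of a different kind: $v$ is an equivariant parameter, and the index $k$ is a power of a tautological bundle rather than the degree of an object.

\subsection{}
Sections \ref{sec DT} and \ref{sec loop} collect what we need about Lagrangians and about quantum loop algebras. Section \ref{sec surface} constructs $S$ and its Hall algebra. The main results are stated in Section \ref{sec main}. We prove the relations along one curve in Section \ref{sec curve}, and those between different curves in Section \ref{sec H}. Section \ref{sec DC} proves Green's formula and completes both proofs. Section \ref{sec remarks} contains some remarks.

\section{Lagrangians and their intersection numbers}\label{sec DT}

\subsection{Weight polynomials}
We work over $\CC$. Let $v$ be an indeterminate, and put
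$$q=v^2,\qquad \nu=-v.$$
An \emph{Artin stack} means a derived Artin stack, locally of finite presentation, whose classical truncation has affine diagonal. The terms finite type, proper and simply connected refer to classical truncations. Proper morphisms are representable, and simply connected stacks are connected.

Let $X$ be of finite type, and let $\mathcal F$ be a complex of monodromic mixed Hodge modules on $X$, or pulled back to $X$. Put
$$\int_X\mathcal F=\sum_{i,n}(-1)^i\dim\gr^W_nH^i_c(X,\mathcal F)\,v^n,\qquad [X]=\int_X\mathbb Q .$$
These series in $v^{-1}$ are rational functions. We have $[\mathbb A^1]=q$, and the half Tate twist $\mathbb L^{1/2}$ contributes the factor $\nu$.

The integral is additive over stratifications. Hence it is unchanged under pullback by a finite type map which is an equivalence on groupoids of $\CC$-points. Pullback to a fibre bundle with fibre $Y$ and connected linear structure group multiplies it by $[Y]$.

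\subsection{Lagrangians}\label{subsec Lag}
We refer to \cite{PTVV}. Let $\MM$ be a derived stack with perfect tangent complex and a $0$-shifted symplectic form $\omega$. A \emph{Lagrangian} is an Artin stack $L\to\MM$ with a null-homotopy of $\omega|_L$ which makes
\begin{equation}\label{eq triangle}
\TT_L\to\TT_\MM\to\TT_L^\vee
\end{equation}
an exact triangle. We shall use two simple facts.
\begin{enumerate}
\item[(a)] On a smooth Artin stack, the space of $0$-shifted closed $2$-forms is discrete and embeds in the ordinary $2$-forms on an atlas. So a null-homotopy is unique, and it exists as soon as the form vanishes on each $H^0(\TT_L)$.
\item[(b)] The triangle \eqref{eq triangle} is exact at any point where $H^\bullet(\TT_L)\to H^\bullet(\TT_\MM)$ is injective with image equal to its own orthogonal.
\end{enumerate}

Let $L,L'$ be Lagrangians such that $Z=L\times_\MM L'$ is Artin. The two null-homotopies give $Z$ a $(-1)$-shifted symplectic form \cite[Theorem 2.9]{PTVV}. Write $K=\det\TT^\vee$. The triangle \eqref{eq triangle} trivializes $K_\MM$ on $L$, so that $K_Z=K_L\otimes K_{L'}$.

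An \emph{orientation} of a $(-1)$-shifted symplectic stack $Z$ is a square root of $K_Z$ on the reduced truncation. It determines a monodromic mixed Hodge module of vanishing cycles $\varphi_Z$ \cite{BBDJS,BBBJ,De}. If the truncation is smooth of dimension $d$, then $\varphi_Z$ is $\mathbb L^{-d/2}$ times a local system with monodromy $\pm1$. Thus
\begin{equation}\label{eq smooth}
\int_Z\varphi_Z=\nu^{-d}[Z]\quad\text{if the truncation is smooth and simply connected.}
\end{equation}

\subsection{The integral identity}
Following \cite{HL}, let
$$\Grad Z=\mathrm{Map}(B\Gm,Z),\qquad \Filt Z=\mathrm{Map}([\mathbb A^1/\Gm],Z).$$
Restriction to $0$ and to $1$ gives maps $\gr:\Filt Z\to\Grad Z$ and $\ev:\Filt Z\to Z$. For a stack of sheaves these are the stacks of graded and of filtered sheaves; in our convention the higher weights form the subobjects. The \emph{attractor} of an open substack $V\subset\Grad Z$ is $\ev:\gr^{-1}(V)\to Z$.

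On $\Grad Z$ we have $\TT_Z=\TT_Z^+\oplus\TT_Z^0\oplus\TT_Z^-$, where $\TT_Z^+$ is the attracting part. Put $K_Z^\pm=\det(\TT_Z^\pm)^\vee$. A $(-1)$-shifted symplectic form on $Z$ pulls back to one on $\Grad Z$, and it identifies $K_Z^+$ with $K_Z^-$. So an orientation of $Z$ induces one of $\Grad Z$.

\begin{Thm}[\cite{KPS,De}]\label{thm integral}
For an oriented $(-1)$-shifted symplectic Artin stack $Z$,
$$\gr_!\ev^*\varphi_Z\simeq\varphi_{\Grad Z}\otimes\mathbb L^{\rk\TT_Z^+/2}.$$
In particular, $\int_{\gr^{-1}(V)}\varphi_Z=\int_V\nu^{\rk\TT_Z^+}\varphi_V$ for every open $V\subset\Grad Z$ of finite type.
\end{Thm}

The statement with Hodge structures is in \cite{De}. A motivic version is in \cite{Bu}.

\section{Drinfeld's presentation of quantum loop algebras}\label{sec loop}

\subsection{Quantum loop algebras}\label{subsec loop}
Let $(a_{ij})_{i,j\in I}$ be an indecomposable symmetric generalized Cartan matrix. The graph $\Gamma$ has $-a_{ij}$ edges between $i\neq j$. Put $\widehat Q=\bigoplus_i\ZZ\alpha_i\oplus\ZZ\delta$, with $(\alpha_i,\alpha_j)=a_{ij}$ and $(\delta,-)=0$. Write $[n]=(v^n-v^{-n})/(v-v^{-1})$.

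The $\CC(v)$-algebra $\ULg$ has generators $x^\pm_{i,k}$, $h_{i,r}$, $K_i^{\pm1}$, where $k\in\ZZ$ and $r\ne0$. The $K_i$ and $h_{j,r}$ commute, $K_ix^\pm_{j,k}K_i^{-1}=v^{\pm a_{ij}}x^\pm_{j,k}$, and
\begin{gather}
[h_{i,r},x^\pm_{j,k}]=\pm\tfrac{[ra_{ij}]}{r}x^\pm_{j,k+r},\label{R1}\\
x^\pm_{i,k+1}x^\pm_{j,l}-v^{\pm a_{ij}}x^\pm_{j,l}x^\pm_{i,k+1}=v^{\pm a_{ij}}x^\pm_{i,k}x^\pm_{j,l+1}-x^\pm_{j,l+1}x^\pm_{i,k},\label{R2}\\
\Sym_{k_1,\dots,k_n}\sum_{s=0}^n(-1)^s\begin{bmatrix}n\\s\end{bmatrix}x^\pm_{i,k_1}\cdots x^\pm_{i,k_s}x^\pm_{j,l}x^\pm_{i,k_{s+1}}\cdots x^\pm_{i,k_n}=0,\label{R3}\\
[x^+_{i,k},x^-_{j,l}]=\delta_{ij}\frac{\psi^+_{i,k+l}-\psi^-_{i,k+l}}{v-v^{-1}}.\label{R4}
\end{gather}
In \eqref{R3} we have $i\ne j$ and $n=1-a_{ij}$. In \eqref{R4},
$$\sum_k\psi^\pm_{i,\pm k}z^k=K_i^{\pm1}\exp\Big(\pm(v-v^{-1})\sum_{r>0}h_{i,\pm r}z^r\Big).$$
The \emph{Drinfeld half} $U^+$ is the algebra with generators $x^+_{i,k}$ and relations \eqref{R2}, \eqref{R3}.

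\subsection{Drinfeld's pairing}\label{subsec pairing}
Let $\BB$ be the $\widehat Q$-graded algebra generated by the $x_{i,k}=x^+_{i,k}$ and by commuting elements $h_{i,r}$, $r>0$, subject to \eqref{R1} and \eqref{R2}. Then $\BB=\BB^+\otimes\BB^0$, where $\BB^+$ is generated by the $x_{i,k}$ and $\BB^0$ by the $h_{i,r}$. Put
$$x_i(z)=\sum_kx_{i,k}z^k,\qquad \xi_i(z)=\exp\sum_{r>0}\frac{h_{i,r}}{[r]}z^r,\qquad \theta_i(z)=\frac{\xi_i(vz)}{\xi_i(v^{-1}z)}.$$
Give $\BB\otimes\BB$ the product $(a\otimes b)(c\otimes d)=v^{(|b|,|c|)}ac\otimes bd$. Drinfeld's coproduct is the algebra map $\rho$ with
$$\rho(\xi_i(z))=\xi_i(z)\otimes\xi_i(z),\qquad \rho(x_i(z))=x_i(z)\otimes1+\theta_i(z)\otimes x_i(z).$$
Each bihomogeneous component of $\rho(y)$ is a finite sum. Drinfeld's pairing is the graded symmetric form with $\{1,1\}=1$, $\{yy',y''\}=\{y\otimes y',\rho(y'')\}$ and
$$\{x_{i,k},x_{i,k}\}=\frac1{1-v^{-2}},\qquad \{h_{i,r},h_{j,r}\}=\frac{[ra_{ij}]}{r(v-v^{-1})}.$$
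Its radical $\mathbf R$ is an ideal and a coideal. The formula for $\rho(x_i(z))$ gives
\begin{equation}\label{eq factor}
\{yh,y'h'\}=\{y,y'\}\{h,h'\}\qquad(y,y'\in\BB^+,\ h,h'\in\BB^0).
\end{equation}

\subsection{The double}
Any algebra $\mathbf A$ with such a coproduct and form has a reduced Drinfeld double
$$\mathbf D\mathbf A=\mathbf A\otimes\CC(v)[K_i^{\pm1}]\otimes\mathbf A,$$
defined as for Hall algebras \cite[\S2]{BS}, with $K_\delta=1$. We write $y^{(+)}$ and $y^{(-)}$ for the two copies of $y\in\mathbf A$. Part (1) below is Drinfeld's construction. All three parts are in \cite[\S\S1.2--1.3]{N}, up to a rescaling of the negative generators.

\begin{Thm}[\cite{N}]\label{thm Negut}
\begin{enumerate}
\item The algebra defined by the relations of \ref{subsec loop} other than \eqref{R3} is isomorphic to $\mathbf D\BB$, by
$$x^+_{i,k}\mapsto x^{(+)}_{i,k},\quad x^-_{i,k}\mapsto-v^{-1}x^{(-)}_{i,-k},\quad h_{i,\pm r}\mapsto\pm h^{(\pm)}_{i,r}\ \ (r>0),\quad K_i\mapsto K_i.$$
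\item The left-hand sides of \eqref{R3} lie in the radical of the form on $\BB^+$.
\item If $\Gamma$ has no multiple edges, they generate this radical as an ideal.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{cor double}
These formulas give an epimorphism $\ULg\to\mathbf D(\BB/\mathbf R)$, whose kernel is generated by the two copies of $\mathbf R$. If $\Gamma$ has no multiple edges, it is an isomorphism, and $\BB/\mathbf R=U^+\otimes\BB^0$.
\end{Cor}

\begin{proof}
The first claim follows from (1), (2) and \eqref{eq factor}. Without multiple edges, the matrix $([ra_{ij}]/[r])$ is $v^r+v^{-r}$ minus the adjacency matrix, so it is invertible. The form on $\BB^0$ is then non-degenerate, and we conclude by (3) and \eqref{eq factor}.
\end{proof}

\section{The category of coherent sheaves on a symplectic surface}\label{sec surface}

\subsection{The surface}
For $i\in I$ let $C_i=\PP^1$. Mark one point of $\mathbb A^1\subset C_i$ for each edge at $i$, all distinct, and let $C_i^\circ\subset C_i$ be the complement of these points. Let $C$ be the nodal curve obtained by identifying the two points of each edge $e$ to a node $p_e$.

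Let $S_i$ be the completion of $T^*C_i^\circ$ along the zero section. For an edge $e$ joining $i$ and $j$, choose affine coordinates $x$ on $C_i$ and $y$ on $C_j$ vanishing at $p_e$. Let $S_e$ be the completion of the $(x,y)$-plane along $xy=0$, with the other marked points removed. Along the punctured axes, glue $S_e$ to $S_i$ by $(x,y)\mapsto y\,dx$ and to $S_j$ by $(x,y)\mapsto-x\,dy$.

Both maps pull the canonical form back to $dy\wedge dx$. We obtain a smooth formal symplectic surface $S$ with reduced scheme $C$.

\subsection{The Grothendieck group and the Euler form}
Let $\Coh(S)$ be the category of coherent sheaves killed by a power of the ideal of $C$. The traces of the projective curves $nC$ give a map
$$\mathrm{tr}:R\Gamma_C(S,\OO_S)\simeq R\Gamma_C(S,\omega_S)=\varinjlim R\Gamma(nC,\omega_{nC})[-1]\to\CC[-2].$$
Duality on these curves gives $\RHom(A,B)\simeq\RHom(B,A)^\vee[-2]$. The normal bundle of $C_i$ is $\omega_{C_i}$, so for sheaves on $C_i$ there is an exact triangle
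\begin{equation}\label{eq adj}
\RHom_{C_i}(A,B)\to\RHom(A,B)\to\RHom_{C_i}(B,A)^\vee[-2].
\end{equation}

Write $\OO_i(k)=\OO_{C_i}(k)$. For $i\ne j$, the complex $\RHom(\OO_i(k),\OO_j(l))$ is $\CC^{-a_{ij}}$ in degree $1$. By d\'evissage $K_0(\Coh S)=\widehat Q$, where $[\OO_i(k)]=\alpha_i+k\delta$ and a point has class $\delta$. The Euler form is $(\,,)$. The Euler form of $C_i$ is
$$\langle r\alpha_i+d\delta,\ r'\alpha_i+d'\delta\rangle=rr'+rd'-dr'.$$

\subsection{The moduli stack}
For a connective commutative dg algebra $R$ and an affine open $U\subset S$, put $U_R=\mathrm{Spec}(\OO_S(U)\otimes R)$. Let $\MM(R)$ be the space of compatible families of perfect complexes on the $U_R$ which vanish away from $C$ and whose fibres over the points of $R$ are sheaves. Then $\MM=\bigsqcup_{\gamma\in\widehat Q}\MM_\gamma$, with tangent complex $\RHom(M,M)[1]$.

The stack $\MM$ is formal rather than Artin. But $\RHom(M,M')$ is a perfect $R$-module, since $C$ is proper, and the isomorphisms are open in its total space. So a fibre product of Artin stacks over $\MM$ is Artin, which is all we need.

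The form $\omega$ is that of \cite[Theorems 2.5 and 2.12]{PTVV}, taken with supports. The construction is local on $S$. An $R$-point gives maps $U_R\to\mathbf{Perf}$ which send the complement of $C$ to the zero object. Pull back the $2$-shifted form $\mathrm{ch}_2$ and keep the differentials in the direction of $R$. By \v Cech descent this is a closed $2$-form on $R$ with coefficients in $R\Gamma_C(S,\OO_S)[2]$, and we apply $\mathrm{tr}$. The underlying pairing is Serre duality, so $\omega$ is symplectic.

The Chern character is defined on the $K$-theory spectrum. On the stack of filtrations
$$M=M^1\supset M^2\supset\dots\supset M^{n+1}=0,\qquad M_a=M^a/M^{a+1},$$
additivity therefore gives a homotopy from $\omega(M)$ to $\sum_a\omega(M_a)$, compatible with refinement. This makes that stack a Lagrangian correspondence between $\MM^n$ and $\MM$, as in \cite{BD}. Indeed non-degeneracy is an open condition, so it may be checked at split filtrations, where \ref{subsec Lag}(b) applies by Serre duality.

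Given Lagrangians $L_1,\dots,L_n$, we thus have the Lagrangian
$$L_1*\dots*L_n\to\MM$$
of filtered sheaves with $M_a$ taken from $L_a$. This operation is associative. The stack $L_1*L_2$ is the total space of $\RHom(M_1,M_2)[1]$ over $L_1\times L_2$.

\subsection{Elementary Lagrangians}
For $\gamma\in\widehat Q$, fix a complex $E_\gamma$ of class $\gamma$, and let $N_\gamma$ be the line bundle $\det\RHom(E_\gamma,M)$ on $\MM$. Up to isomorphism it depends only on $\gamma$, and multiplicatively.

An \emph{orientation} of a Lagrangian $L\to\MM_\gamma$ is a square root of $K_L\otimes N_\gamma$. Orientations of $L$ and $L'$ give one of $L\times_\MM L'$. A simply connected Lagrangian has at most one orientation up to isomorphism.

Call a Lagrangian $Y$ \emph{elementary} if it is smooth, simply connected and orientable, and $Y\to\MM$ is bijective on automorphism groups. By \eqref{eq triangle}, $H^\bullet(\TT_Y)$ then embeds in $H^\bullet(\TT_\MM)$, so scalars act trivially on it. Hence placing the sheaf in any single weight identifies $Y$ with an open substack of $\Grad Y$. A \emph{word} is a product $Y_1*\dots*Y_n$ of elementary Lagrangians, its \emph{letters}.

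\begin{Lem}
Every word is simply connected and orientable.
\end{Lem}

\begin{proof}
Let $L_1,L_2$ have these two properties and classes $\alpha,\beta$. Scaling contracts $L_1*L_2$ onto $L_1\times L_2$. So it is enough to find a square root of
$$D=\det\RHom(M_1,M_2)\otimes N_\alpha(M_2)\otimes N_\beta(M_1)$$
on $L_1\times L_2$. For fixed $M_1$ this bundle is $N_\alpha^2$. For fixed $M_2$ it is trivial, by Serre duality. Since $H^1(L_a,\ZZ/2)=0$, the K\"unneth formula gives $c_1(D)\equiv0$ modulo $2$. So $D$ is a square by the Kummer sequence.
\end{proof}

\begin{Lem}
The stack $Y=\Coh_\gamma(C_i)$ of sheaves of class $\gamma$ on $C_i$ is an elementary Lagrangian. A word in such letters is proper over $\MM$.
\end{Lem}

\begin{proof}
The stack $Y$ is smooth and connected. The form vanishes on $\Ext^1_{C_i}(M,M)$, because it factors through $\Ext^2_{C_i}(M,M)=0$. By \eqref{eq adj} and \ref{subsec Lag}(a),(b), $Y$ is Lagrangian. It has a dense open substack which is either $[\mathfrak{gl}_d/GL_d]$ or the classifying stack of a connected group, so it is simply connected.

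In $K$-theory, the universal sheaf is $V_0\boxtimes\OO+V_1\boxtimes\OO(-1)$. So for a fixed sheaf $E$ of class $\gamma$ on $C_i$,
$$K_Y=\det\RHom_{C_i}(M,M)\simeq\det\RHom_{C_i}(E,M)\otimes\det\RHom_{C_i}(M,E).$$
By \eqref{eq adj}, $K_Y\otimes N_\gamma$ is the square of the first factor. Finally, over a family of sheaves, a word in these letters is closed in a flag Quot scheme.
\end{proof}

We shall use the elementary Lagrangians
$$\bt_{i,d}=\Coh_{d\delta}(C_i),\qquad \bc_{i,k}=\Coh_{\alpha_i+k\delta}(C_i),\qquad u_{i,k}=\{\OO_i(k)\}/\Gm .$$
The third is open in the second. The first and third are of finite type, and $\bt_{i,0}$ is the empty word. We write $\bt_i(z)=\sum_d\bt_{i,d}z^d$, and similarly $\bc_i(z)$ and $u_i(z)$.

\subsection{The Hall algebra}
Order $I$. Let $\epsilon$ be the bicharacter of $\widehat Q$, trivial on $\delta$, with $\epsilon(\alpha_i,\alpha_j)=(-1)^{a_{ij}}$ for $i<j$ and $1$ otherwise. Then $\epsilon(\alpha,\beta)\epsilon(\beta,\alpha)=(-1)^{(\alpha,\beta)}$. We multiply words of classes $\gamma,\gamma'$ by
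$$G\,G'=\epsilon(\gamma,\gamma')\,G*G'.$$
Let $\mathscr F$ be the resulting free $\CC(v)$-algebra on the elementary Lagrangians of finite type and non-zero class.

If $L$ is an oriented Lagrangian proper over $\MM$ and $G\in\mathscr F$ is a word, then $Z=L\times_\MM G$ is of finite type. Put
$$\DT(L,G)=\int_Z\varphi_Z.$$
This replaces the pairing between arbitrary and finitely supported functions. The \emph{Hall algebra} $\mathbf H(S)$ is the quotient of $\mathscr F$ by the largest ideal on which all the functionals $\DT(L,-)$ vanish.

\section{Main results}\label{sec main}

\subsection{}\label{subsec kappa}
Let $\mathscr F_0\subset\mathscr F$ be the subalgebra generated by the $u_{i,k}$ and $\bt_{i,d}$. Let $G$ be a word in these letters, and let $F$ be a word in the letters $\bc_{i,k}$ and $\bt_{i,d}$. A point of $Z=F\times_\MM G$ is a sheaf $M$ with two flags.

Multiple edges require a weight on the components of $Z$. Let $\det_iF$ be the product of the determinants of the steps of the first flag whose letters belong to $C_i$. It is a line bundle on $C_i$. Define $\det_iG$ in the same way. Over $C_i^\circ$, both are the determinant of the direct image of $M$ under $S_i\to C_i^\circ$.

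So $\det_iF\otimes(\det_iG)^{-1}$ has a section which is invertible on $C_i^\circ$. For an edge $e$ joining $i<j$, let $o_e$ be the order of this section at $p_e$. It is locally constant on $Z$. Label the $m=-a_{ij}$ edges joining $i$ and $j$ by the integers $n_e=m-1,m-3,\dots,1-m$. With $\gamma$ the class of $G$, put
$$\kappa=\sum_en_eo_e,\qquad \{F,G\}_S=\nu^{(\gamma,\gamma)/2}\int_Zv^\kappa\varphi_Z.$$
If $\Gamma$ has no multiple edges, then $\kappa=0$ and this is $\nu^{(\gamma,\gamma)/2}\DT(F,G)$.

\subsection{}
A line bundle is a rank one sheaf without torsion. In the Hall algebra of $\PP^1$ this is expressed by the formula
\begin{equation}\label{eq subst}
u_i(z)=\bc_i(z)\,\bt_i(\nu^{-1}z)^{-1}.
\end{equation}
We use \eqref{eq subst} as a substitution in the first argument of $\{\,,\}_S$. This defines a bilinear form on $\mathscr F_0$, the \emph{Green form}. The \emph{composition algebra} $\mathbf C(S)$ is $\mathscr F_0$ modulo the radical of this form. Define elements $T_{i,r}$ by
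$$\bt_i(-z)=\exp\sum_{r>0}\frac{T_{i,r}}{[r]}z^r.$$

\begin{Thm}\label{thm double}
Let $\Gamma$ be any connected graph without loops.
\begin{enumerate}
\item The Green form is given by finite sums and is symmetric. Its radical is an ideal. The product of $\mathbf C(S)$ has an adjoint, which is an algebra map as in \ref{subsec pairing}. So the double $\mathbf{DC}(S)$ is defined.
\item There is an epimorphism $\Xi:\ULg\to\mathbf{DC}(S)$ with
$$x^+_{i,k}\mapsto u^{(+)}_{i,k},\quad x^-_{i,k}\mapsto-v^{-1}u^{(-)}_{i,-k},\quad h_{i,\pm r}\mapsto\pm T^{(\pm)}_{i,r}\ \ (r>0),\quad K_i\mapsto K_i.$$
The Green form corresponds to Drinfeld's pairing, and the kernel of $\Xi$ is generated by the two copies of the radical $\mathbf R$.
\item If $\Gamma$ has no multiple edges, then $\Xi$ is an isomorphism.
\end{enumerate}
\end{Thm}

The restriction in (3) cannot be dropped: already for $a_{ij}=-2$ the radical contains relations which do not follow from \eqref{R3} \cite{N}.

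\subsection{}
In $\mathbf C(S)$, relations are tested only against words in the $\bc_{i,k}$ and $\bt_{i,d}$. The next theorem says that the relations among line bundles hold against every proper oriented Lagrangian.

\begin{Thm}\label{thm half}
If $\Gamma$ has no multiple edges, then $x^+_{i,k}\mapsto u_{i,k}$ defines an injective algebra homomorphism $U^+\to\mathbf H(S)$.
\end{Thm}

\section{Relations along one curve}\label{sec curve}

\subsection{Cutting a Lagrangian}
Fix a proper oriented Lagrangian $L$ and two words $a,b\in\mathscr F$. Let $Y$ be a word, not necessarily of finite type, and put $Z=L\times_\MM(a*Y*b)$. For a stack $X\to Y$ with $X$ of finite type, define
$$|X|_Y=\int_{X\times_YZ}\varphi_Z.$$
If $Y$ is of finite type, write $|Y|=|Y|_Y$. A homogeneous linear relation among words holds in $\mathbf H(S)$ if and only if it holds for $|\cdot|$ for all $L,a,b$.

Suppose that a smooth word $Y'$ of finite type is an open substack of $Y$ over $\MM$. Its null-homotopy and the orientation of $a*Y'*b$ are unique, so
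\begin{equation}\label{eq open}
|Y'|_Y=|Y'|.
\end{equation}

\begin{Lem}\label{lem cut}
Let $A,B$ be elementary and of finite type. Suppose that $A\times B$ is an open substack of $\Grad Y$ over $\Grad\MM$, with $A$ in weight $0$ and $B$ in weight $1$. Let $X\to Y$ be its attractor. Then
$$|X|_Y=\nu^{-\rk\TT_Y^-}\,|A*B|.$$
\end{Lem}

\begin{proof}
Put $L'=a*Y*b$ and $L''=a*A*B*b$, and let $Z',Z''$ be their intersections with $L$. Give the letters of $L''$ consecutive increasing weights, with $A$ in weight $0$. Let $W$ be the cartesian product of these letters. It is smooth and simply connected.

The extensions of an earlier letter by a later one are attracting. So $W$ is open in both $\Grad L'$ and $\Grad L''$, with attractors $X\times_YL'$ and $L''$. Hence
$$V=\Grad L\times_{\Grad\MM}W$$
is open in both $\Grad Z'$ and $\Grad Z''$. It is proper over $W$, so of finite type.

The map $Z'\to L'$ is proper. By the valuative criterion, a map $[\mathbb A^1/\Gm]\to L'$ lifts uniquely to $Z'$ once it is lifted at $1$. So the attractor of $V$ in $Z'$ has the same groupoid of $\CC$-points as $X\times_YZ'$. Likewise its attractor in $Z''$ has the same groupoid of $\CC$-points as $Z''$.

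Theorem \ref{thm integral} now expresses $|X|_Y$ and $|A*B|$ as integrals over $V$. By \eqref{eq triangle}, the two exponents of $\nu$ differ by
$$\rk\TT_Y^+-\rk\TT^+_{A*B}=\rk\TT_Y^+-\rk\TT^+_\MM=-\rk\TT_Y^-,$$
all ranks being taken on $A\times B$. It remains to see that $Z'$ and $Z''$ induce the same oriented symplectic structure on $V$.

The form on $V$ is made from two null-homotopies of $\omega$, one on $\Grad L$ and one on $W$. The second is unique by \ref{subsec Lag}(a). So the forms agree.

On $W$, the triangle \eqref{eq triangle} gives $K^+_{L'}\simeq K^-_{L'}\otimes K^+_\MM$. Therefore
$$K_{L'}\simeq K_W\otimes K^+_\MM\otimes(K^-_{L'})^2,$$
and the orientation of $L'$ gives a square root of $K_W\otimes K^+_\MM\otimes N_\gamma$, where $\gamma$ is the total class. This line bundle does not involve $L'$. Its square root is unique, as $W$ is simply connected.

The duality on $\TT_{Z'}$ is assembled from the triangles \eqref{eq triangle} for $L$ and $L'$. So, up to sign, the isomorphism $K^+_{Z'}\simeq K^-_{Z'}$ is the product of the isomorphism above, its analogue for $L$, and $K^+_\MM\otimes K^-_\MM\simeq\OO$. Signs do not affect square roots over $\CC$. The induced orientation of $V$ thus depends only on $L$ and on the square root on $W$, and it is the same for $L''$.
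\end{proof}

\begin{Cor}\label{cor cut}
Let $A,B$ be elementary, of finite type and of classes $\alpha,\beta$.
\begin{enumerate}
\item For the map $A\times B\to A*B$ given by split extensions,
$$|A\times B|_{A*B}=\nu^{(\alpha,\beta)}|B*A|.$$
\item Suppose that $A,B$ are open in $\Coh(C_i)$. Let $Y=\Coh_{\alpha+\beta}(C_i)$, and let $A\diamond B\to Y$ be the stack of extensions on $C_i$ with quotient in $A$ and subsheaf in $B$. Then
$$|A*B|=\nu^{-\langle\beta,\alpha\rangle}|A\diamond B|_Y.$$
\end{enumerate}
\end{Cor}

\begin{proof}
For (1), put $B$ in weight $0$ and $A$ in weight $1$ inside $A*B$. The attractor is $A\times B$, and $\TT^-=\RHom(M_A,M_B)[1]$. For (2), the attractor is $A\diamond B$, and $\TT_Y^-=\RHom_{C_i}(M_B,M_A)[1]$.
\end{proof}

Since $-\langle\beta,\alpha\rangle=\langle\alpha,\beta\rangle-(\alpha,\beta)$, part (2) is Ringel's twisted product, up to rescaling the graded pieces.

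\subsection{The relations}
We can now transport Kapranov's relations \cite{K} to $\mathbf H(S)$.

\begin{Lem}\label{lem vertex}
In $\mathbf H(S)$ the $u_{i,k}$ satisfy \eqref{R2} for $i=j$, and
$$\bt_{i,d}\,u_{i,k}=\sum_{s=0}^d(-1)^s[s+1]\,u_{i,k+s}\,\bt_{i,d-s}.$$
\end{Lem}

\begin{proof}
Let $E$ be a bundle of rank $2$ and degree $n$ on $C_i$. Let $g_E(l)$ be the weight polynomial of the variety of its line subbundles of degree $l$. By Corollary \ref{cor cut}(2),
$$|u_{i,n-l}*u_{i,l}|=\nu^{-n-1}\sum_Eq^lg_E(l)\,|B\mathrm{Aut}E|_Y.$$
Put $h(l)=\dim\Hom(\OO(l),E)$ and $f(l)=q^{h(l)+l}$. Saturating a subsheaf gives
$$\sum_{s\ge0}[\PP^s]\,g_E(l+s)=\frac{q^{h(l)}-1}{q-1}.$$
Hence $(q-1)q^lg_E(l)=f(l)-(1+q^{-1})f(l+1)+q^{-1}f(l+2)$. With $c=q+1+q^{-1}$, we get
\begin{align*}
D(l)&:=(q-1)\big(q^lg_E(l)-q\cdot q^{l+1}g_E(l+1)\big)\\
&\phantom{:}=f(l)-cf(l+1)+cf(l+2)-f(l+3).
\end{align*}
Riemann--Roch and $E^\vee\simeq E(-n)$ give $f(l)=f(n+2-l)$. So $D(k)+D(l)=0$ when $k+l+1=n$. This is \eqref{R2}.

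For the second relation, stratify $\bc_{i,k+d}$ by the length $d-s$ of the torsion. The strata are the stacks $u_{i,k+s}\diamond\bt_{i,d-s}$. Over such a stratum, $\bt_{i,d}\diamond u_{i,k}$ is an $\mathbb A^{d-s}$-bundle over a $\PP^s$-bundle. By Corollary \ref{cor cut}(2), the coefficient is
$$\nu^{-d}q^{d-s}[\PP^s]\nu^{s-d}=\nu^{-s}[\PP^s]=(-1)^s[s+1].\qedhere$$
\end{proof}

\section{Relations in $\mathbf H(S)$}\label{sec H}

In this section $\Gamma$ has no multiple edges. If $a_{ij}=0$, then $u_{i,k}$ and $u_{j,l}$ commute by Corollary \ref{cor cut}(1), and this gives \eqref{R2} and \eqref{R3}. So assume that $C_i$ and $C_j$ meet, at the node $p$.

\subsection{Two line bundles}
Let $\OO(k,l)$ be the line bundle of bidegree $(k,l)$ on $C_i\cup C_j$. It is the non-split extension of $\OO_i(k)$ by $\OO_j(l-1)$, and also that of $\OO_j(l)$ by $\OO_i(k-1)$. Thus $P_{k,l}=\{\OO(k,l)\}/\Gm$ is the open orbit in
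$$u_{i,k}*u_{j,l-1}=[\mathbb A^1/\Gm^2].$$
In particular it is an elementary Lagrangian.

\begin{Lem}\label{lem edge}
In $\mathbf H(S)$ we have
\begin{align*}
u_{i,k}*u_{j,l}&=P_{k,l+1}+\nu^{-1}u_{j,l}*u_{i,k},\\
u_{j,l}*u_{i,k}&=P_{k+1,l}+\nu^{-1}u_{i,k}*u_{j,l},\\
u_{i,k}*P_{k,l}&=\nu\,P_{k,l}*u_{i,k}.
\end{align*}
\end{Lem}

\begin{proof}
Cut $[\mathbb A^1/\Gm^2]$ into its open and closed orbits. Applying \eqref{eq open} to the first and Corollary \ref{cor cut}(1) to the second gives the first two identities.

We have $\Hom(\OO(k,l),\OO_i(k))=\CC$ and $\Hom(\OO_i(k),\OO(k,l))=0$, and the Euler form of these sheaves is $1$. By Serre duality, $\RHom(\OO(k,l),\OO_i(k))=\CC$. Hence $P_{k,l}*u_{i,k}=B(\mathbb G_a\rtimes\Gm^2)$, and the map from $P_{k,l}\times u_{i,k}$ to it has fibre $\mathbb A^1$. Corollary \ref{cor cut}(1) gives $q\,|P_{k,l}*u_{i,k}|=\nu\,|u_{i,k}*P_{k,l}|$.
\end{proof}

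Put $\epsilon=\epsilon(\alpha_i,\alpha_j)=-\epsilon(\alpha_j,\alpha_i)$. In terms of the product of $\mathbf H(S)$, the first two identities read
$$u_{i,k+1}u_{j,l}-v^{-1}u_{j,l}u_{i,k+1}=\epsilon P_{k+1,l+1}=v^{-1}u_{i,k}u_{j,l+1}-u_{j,l+1}u_{i,k}.$$
This is \eqref{R2}. The third reads $u_{i,k}P_{k,l+1}=vP_{k,l+1}u_{i,k}$, that is,
\begin{equation}\label{eq serre}
u_{i,k}^2u_{j,l}-[2]u_{i,k}u_{j,l}u_{i,k}+u_{j,l}u_{i,k}^2=0.
\end{equation}

\subsection{Torsion on the neighbouring curve}
\begin{Lem}\label{lem hecke}
In $\mathbf H(S)$ we have $\bt_{j,d}\,u_{i,k}=u_{i,k}\,\bt_{j,d}+u_{i,k+1}\,\bt_{j,d-1}$ for $d\ge1$.
\end{Lem}

\begin{proof}
Let $E=\OO_i(k+1)$, with fibre $E_p$. For torsion sheaves $T,T'$ on $C_j$, adjunction gives
\begin{align*}
\RHom(T,E(-p))[1]&=\RHom_{C_j}(T,E_p),\\
\RHom(E,T')&=\RHom_{C_j}(E_p,T').
\end{align*}
By the first formula, $\bt_{j,d}*u_{i,k}$ is the stack of maps $T\to E_p$, and the corresponding extension is $T\times_{E_p}E$. The zero maps form a closed substack. It contributes $u_{i,k}*\bt_{j,d}$, by Corollary \ref{cor cut}(1).

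The complement is the smooth stack of exact sequences $0\to T'\to T\to E_p\to0$ on $C_j$. By the second formula it is isomorphic over $\MM$ to $u_{i,k+1}*\bt_{j,d-1}$. Now apply \eqref{eq open}.
\end{proof}

\subsection{The Serre relations}
We shift indices by an adjoint action, as in \cite{DJX}. For a Laurent polynomial $f(z_1,z_2)$, define $\sigma(f,l)$ by linearity from
$$\sigma(z_1^{k_1}z_2^{k_2},l)=u_{i,k_1}u_{i,k_2}u_{j,l}-[2]u_{i,k_1}u_{j,l}u_{i,k_2}+u_{j,l}u_{i,k_1}u_{i,k_2}.$$
Lemmas \ref{lem vertex} and \ref{lem hecke} give
$$[\bt_{j,1},\sigma(f,l)]=\sigma((z_1+z_2)f,l)-[2]\sigma(f,l+1).$$
So the space of all $f$ with $\sigma(f,l)=0$ for every $l$ is stable under multiplication by $z_1+z_2$. By \eqref{eq serre} it contains every $(z_1z_2)^k$. Hence it contains all symmetric $f$, which is \eqref{R3}.

This proves that the homomorphism of Theorem \ref{thm half} exists.

\section{Relations in $\mathbf{DC}(S)$}\label{sec DC}

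Multiple edges are allowed again.

\subsection{The intersection of two curves}
Define $p_{ji}(d)$ and $\pi_{ji}(d)$ by
\begin{align*}
\sum_dp_{ji}(d)(-z)^d&=\exp\sum_{r>0}\frac{[ra_{ij}]}{[r]}\frac{z^r}r,\\
\sum_d\pi_{ji}(d)z^d&=\exp\sum_{r>0}\frac{[ra_{ij}]}{[r](v^r-v^{-r})}\frac{z^r}r.
\end{align*}
The scheme $C_i\cap C_j$ is $\PP^1$ or a reduced finite set. So the Hilbert scheme $\Hilb^d(C_i\cap C_j)$ and the stack $\Coh_{d\delta}(C_i\cap C_j)$ are smooth, with simply connected components.

Give each component $X$ the weight $\nu^{-\dim X}[X]$. For $i\ne j$, multiply this by $v^{\pm\sum n_ed_e}$, where $d_e$ is the length at $p_e$ and the sign is fixed.

\begin{Lem}\label{lem local}
The total weight of $\Hilb^d(C_i\cap C_j)$ is $p_{ji}(d)$. That of $\Coh_{d\delta}(C_i\cap C_j)$ is $\pi_{ji}(d)$.
\end{Lem}

\begin{proof}
Let $i=j$. The Hilbert schemes are projective spaces, and
$$\sum_d\nu^{-d}[\PP^d](-z)^d=\frac1{(1-vz)(1-v^{-1}z)}.$$
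A torsion sheaf on $\mathbb A^1$ is a matrix up to conjugacy, and one at $\infty$ is a nilpotent matrix. By Euler's identities,
$$\sum_d[\bt_{i,d}]z^d=\sum_d\frac{q^{d^2}z^d}{[GL_d]}\cdot\sum_d\frac{q^{d^2-d}z^d}{[GL_d]}=\exp\sum_{r>0}\frac{q^r+1}{q^r-1}\frac{z^r}r.$$

Let $i\ne j$, and put $t=v^{\pm n_e}$. The node $p_e$ contributes the factor $1-tz$ to the first series. To the second it contributes
$$\sum_d\frac{\nu^{d^2}(tz)^d}{[GL_d]}=\sum_d\frac{(vtz)^d}{(1-q)\cdots(1-q^d)}=\exp\sum_{r>0}\frac{-t^r}{v^r-v^{-r}}\frac{z^r}r.$$
Finally, $-\sum_ev^{\pm rn_e}=[ra_{ij}]/[r]$.
\end{proof}

\subsection{Green's formula}
Let $F=F_1\cdots F_m$ be a product of letters $\bc,\bt$, where $F_a$ lies on $C_{j_a}$ and has class $\beta_a$. Let $G=G_1\cdots G_n$ be a product of letters $u,\bt$, where $G_b$ lies on $C_{i_b}$ and has class $\gamma_b$.

A \emph{relative position} is a matrix $\mu=(\mu_{ab})$ with row sums $\beta_a$ and column sums $\gamma_b$, subject to two conditions.
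\begin{itemize}
\item Each entry is $d_{ab}\delta$ with $d_{ab}\ge0$, or lies in $\alpha_{i_b}+\ZZ\delta$. The second case requires $j_a=i_b$.
\item All entries below an entry of the second kind vanish.
\end{itemize}
Put
$$A(\mu)=\sum_a\sum_{b<b'}\langle\mu_{ab'},\mu_{ab}\rangle,\qquad B(\mu)=\sum_{a<a'}\sum_{b<b'}(\mu_{ab'},\mu_{a'b}).$$
Taking products over the entries of the first kind in column $b$, put
$$w_b(\mu)=\begin{cases}(1-v^{-2})^{-1}\prod_ap_{j_ai_b}(d_{ab})&\text{if $G_b$ is a line bundle,}\\ \prod_a\pi_{j_ai_b}(d_{ab})&\text{if $G_b$ is torsion.}\end{cases}$$

\begin{Prop}\label{prop Green}
We have $\{F,G\}_S=\sum_\mu\nu^{A(\mu)}v^{B(\mu)}\prod_bw_b(\mu)$.
\end{Prop}

\begin{proof}
Let $Z$ be the intersection of the two underlying words. At a point of $Z$, put $M_{ab}=\gr_a^F\gr_b^GM$. This is a sheaf on $C_{j_a}\cap C_{i_b}$. A line bundle has no torsion subsheaf, so the classes of the $M_{ab}$ form a relative position.

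\emph{The strata.} Refine the second flag by the first on each torsion step $G_b$, and leave the line bundle steps whole. The steps of the new filtration are labelled by $b$ for a line bundle, and by pairs $(a,b)$ for torsion. Give them consecutive weights, ordered by $b$ and then by $a$. The associated graded sheaf, with its two induced flags, is again a point of $Z$. So we have a point of $\Filt Z$.

Let $Z_\mu\subset\Grad Z$ be the open and closed substack defined by the following conditions.
\begin{itemize}
\item The part of weight $b$ lies in the $b$-th step of the second flag, and its steps for the first flag have classes $\mu_{ab}$.
\item The part of weight $(a,b)$ has class $\mu_{ab}$, and lies in the $a$-th step of the first flag and the $b$-th step of the second.
\end{itemize}
A filtration whose associated graded lies in $Z_\mu$ must refine the second flag, and must agree with the first flag on each torsion step. So it is the filtration just constructed. Hence $\bigsqcup_\mu\gr^{-1}(Z_\mu)\to Z$ is an equivalence on $\CC$-points. Only finitely many $\mu$ occur, as $Z$ is of finite type.

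\emph{The centres.} A flag in a line bundle is a sequence of effective divisors. So the truncation of $Z_\mu$ is the product over $b$ of
$$B\Gm\times\prod_a\Hilb^{d_{ab}}(C_{j_a}\cap C_{i_b})\qquad\text{or}\qquad\prod_a\Coh_{d_{ab}\delta}(C_{j_a}\cap C_{i_b}),$$
according as $G_b$ is a line bundle or torsion.

The function $\kappa$ is locally constant, so it can be computed on $Z_\mu$. If $j_a=i_b$, the piece $M_{ab}$ contributes equally to the two determinants in \ref{subsec kappa}. If $j_a\ne i_b$, it contributes $\pm\sum n_ed_e$ to $\kappa$, where $d_e$ is its length at $p_e$ and the sign is $+$ for $j_a<i_b$. Let $\ell$ be the number of line bundles in $G$. By \eqref{eq smooth} and Lemma \ref{lem local},
$$\int_{Z_\mu}v^\kappa\varphi_{Z_\mu}=\nu^{-\ell}\prod_bw_b(\mu).$$

\emph{The exponent.} We have $\rk\TT_Z^+=\rk\TT_F^++\rk\TT_G^+-\rk\TT_\MM^+$. Euler forms between torsion sheaves vanish, so the refinement inside a column does not affect these ranks. The last two terms therefore cancel.

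In $K$-theory, $\TT_F$ is the sum of the $\RHom_{C_{j_a}}(M_a,M_a)[1]$ and the $\RHom(M_a,M_{a'})[1]$ for $a<a'$. Hence
\begin{align*}
\rk\TT_Z^+&=-\sum_{b<b'}\Big(\sum_a\langle\mu_{ab},\mu_{ab'}\rangle+\sum_{a<a'}(\mu_{ab},\mu_{a'b'})\Big)\\
&=A(\mu)+B(\mu)-\sum_{b<b'}(\gamma_b,\gamma_{b'}).
\end{align*}
Also $(\gamma,\gamma)/2=\ell+\sum_{b<b'}(\gamma_b,\gamma_{b'})$. So Theorem \ref{thm integral} gives
$$\nu^{(\gamma,\gamma)/2}\int_Zv^\kappa\varphi_Z=\sum_\mu\nu^{A(\mu)+B(\mu)}\prod_bw_b(\mu).$$

\emph{The signs.} Consider two entries of $\mu$ of the second kind, of classes $\alpha$ and $\beta$. If they occur in the same order in $F$ and in $G$, their signs $\epsilon$ cancel. Otherwise these signs multiply to $(-1)^{(\alpha,\beta)}$. The total sign is $(-1)^{B(\mu)}$, which turns $\nu^{B(\mu)}$ into $v^{B(\mu)}$.
\end{proof}

\subsection{Comparison with Drinfeld's pairing}
Let $\tau:\mathscr F_0\to\BB$ be the surjective algebra map with
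$$\tau(u_i(z))=x_i(z),\qquad \tau(\bt_i(z))=\xi_i(-z).$$
The graded dual $\BB^*$ is an algebra under the transpose of $\rho$. The map $y\mapsto\{y,-\}$ is a homomorphism $\BB\to\BB^*$. On homogeneous components, the product of $\BB^*$ is continuous for pointwise convergence, with $\CC(v)$ discrete.

By \eqref{eq factor}, the coefficients of
$$\bar x_i(z)=x_i(z)\,\xi_i(v^{-1}z)$$
converge in $\BB^*$. Define $\bar\tau(F)\in\BB^*$ multiplicatively, by $\bar\tau(\bc_i(z))=\bar x_i(z)$ and $\bar\tau(\bt_i(z))=\xi_i(-z)$.

\begin{Lem}\label{lem compare}
We have $\{F,G\}_S=\{\bar\tau(F),\tau(G)\}$.
\end{Lem}

\begin{proof}
From \ref{subsec pairing} we get, as an identity of functionals on $\BB\otimes\BB$,
$$\rho(\bar x_i(z))=\bar x_i(z)\otimes\xi_i(v^{-1}z)+\xi_i(vz)\otimes\bar x_i(z).$$
Note that $\xi_i(v^{\pm1}z)=\bar\tau(\bt_i(\nu^{\pm1}z))$. So the $n$-fold coproduct of $\bar\tau(F_a)$ is a sum over decompositions $\beta_a=\sum_b\mu_{ab}$. Each term is the tensor product of the images of the letters $F_{ab}$ of class $\mu_{ab}$ on $C_{j_a}$, with coefficient $\nu^{\sum_{b<b'}\langle\mu_{ab'},\mu_{ab}\rangle}$. Multiplying these in the twisted tensor product gives
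$$\{\bar\tau(F),\tau(G)\}=\sum_\mu\nu^{A(\mu)}v^{B(\mu)}\prod_b\{\bar\tau(F_{1b}\cdots F_{mb}),\tau(G_b)\}.$$
Here the second condition on $\mu$ is not yet imposed.

The series $\xi_i$ and $\theta_i$ are group-like, and the value of $\{h_{j,r},h_{i,r}\}$ gives
\begin{align*}
\{\xi_j(-z),\xi_i(-w)\}&=\sum_d\pi_{ji}(d)(zw)^d,\\
\{\xi_j(-z),\theta_i(w)\}&=\sum_dp_{ji}(d)(zw)^d.
\end{align*}
By the first formula, a torsion column contributes $w_b(\mu)$.

For a line bundle column, \eqref{eq factor} gives $\{yh,x_{i,k}\}=0$ for all $y\in\BB$ and all $h\in\BB^0$ of positive degree. This imposes the second condition on $\mu$, and it lets us replace $\bar x$ by $x$. The second formula then shows that the column contributes $w_b(\mu)$. Now compare with Proposition \ref{prop Green}.
\end{proof}

\subsection{Proof of Theorem \ref{thm double}}
Under $\bar\tau$, the right-hand side of \eqref{eq subst} becomes
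$$\bar x_i(z)\,\xi_i(v^{-1}z)^{-1}=x_i(z),$$
and the sums converge in $\BB^*$ by \eqref{eq factor}. By Lemma \ref{lem compare} and continuity, the sum defining the Green form is finite, and
$$\{G',G\}_S=\{\tau(G'),\tau(G)\}\qquad(G,G'\in\mathscr F_0).$$
Since $\tau$ is surjective, the radical of the Green form is $\tau^{-1}(\mathbf R)$. So $\tau$ induces an isometric algebra isomorphism
$$\mathbf C(S)\simeq\BB/\mathbf R,\qquad u_{i,k}\mapsto x_{i,k},\quad T_{i,r}\mapsto h_{i,r}.$$
Under it, the adjoint of the product is $\rho$. This proves (1). Parts (2) and (3) follow from Corollary \ref{cor double}.\qed

\subsection{Proof of Theorem \ref{thm half}}
The homomorphism was constructed in Section \ref{sec H}. Let $G$ be a polynomial in the $u_{i,k}$ which vanishes in $\mathbf H(S)$. The words $F$ above are proper and oriented, and $\kappa=0$. So $\{F,G\}_S=0$ for all $F$, and hence $\tau(G)\in\mathbf R$. By Corollary \ref{cor double}, the corresponding element of $U^+$ is zero.\qed

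\section{Remarks}\label{sec remarks}

\subsection{Other surfaces}
The projections $S_i\to C_i^\circ$ were used only to define $\kappa$. So for a graph without multiple edges, both theorems hold for the completion of any smooth symplectic surface along a nodal configuration of smooth rational curves with dual graph $\Gamma$. Minimal resolutions of Kleinian singularities give the quantum affine algebras of type ADE. Fibres of type $I_n$ ($n\ge3$) and $I_n^*$ in elliptic K3 surfaces give quantum toroidal algebras of types $A$ and $D$.

Formal surfaces cannot be avoided in general. By the Hodge index theorem, the configuration does not fit in an algebraic surface when the Cartan matrix has two negative eigenvalues.

\subsection{Comparison with weighted projective lines}
For star-shaped $\Gamma$, our half of $\ULg$ differs from that of \cite{S,DJX}. There the generators $x^+_{i,k}$ are line bundles only at the central vertex, and on the branches those with $k<0$ belong to the opposite half. Here all vertices are treated alike, and the adjoint of the Hall product is exactly Drinfeld's coproduct.

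\subsection{What is not proved}
We have not treated non-symmetric Cartan matrices. Our invariants are weight polynomials over $\CC$, and we have not constructed a version over finite fields. Finally, we have shown that the torsion classes $\bt_{i,d}$ commute in $\mathbf C(S)$, but not that they commute in $\mathbf H(S)$. Neither theorem needs this.

\begin{thebibliography}{BBDJS}

\bibitem[BK]{BK} P. Baumann, C. Kassel, \emph{The Hall algebra of the category of coherent sheaves on the projective line}, J. Reine Angew. Math. 533 (2001).

\bibitem[BBBJ]{BBBJ} O. Ben-Bassat, C. Brav, V. Bussi, D. Joyce, \emph{A `Darboux theorem' for shifted symplectic structures on derived Artin stacks, with applications}, Geom. Topol. 19 (2015).

\bibitem[BBDJS]{BBDJS} C. Brav, V. Bussi, D. Dupont, D. Joyce, B. Szendr\H oi, \emph{Symmetries and stabilization for sheaves of vanishing cycles}, J. Singul. 11 (2015).

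\bibitem[BD]{BD} C. Brav, T. Dyckerhoff, \emph{Relative Calabi--Yau structures II: shifted Lagrangians in the moduli of objects}, Selecta Math. 27 (2021).

\bibitem[Bu]{Bu} C. Bu, \emph{A motivic integral identity for $(-1)$-shifted symplectic stacks}, Moduli 2 (2025).

\bibitem[BS]{BS} I. Burban, O. Schiffmann, \emph{The composition Hall algebra of a weighted projective line}, J. Reine Angew. Math. 679 (2013), arXiv:1003.4412.

\bibitem[De]{De} P. Descombes, \emph{Hyperbolic localization in Donaldson--Thomas theory}, arXiv:2506.22400.

\bibitem[DPSSV]{DPSSV} D.-E. Diaconescu, M. Porta, F. Sala, O. Schiffmann, E. Vasserot, \emph{Cohomological Hall algebras of one-dimensional sheaves on surfaces and Yangians}, preprint (2025).

\bibitem[DJX]{DJX} R. Dou, Y. Jiang, J. Xiao, \emph{Hall algebra approach to Drinfeld's presentation of quantum loop algebras}, Adv. Math. 231 (2012), arXiv:1002.1316.

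\bibitem[Dr]{Dr} V. Drinfeld, \emph{A new realization of Yangians and of quantum affine algebras}, Soviet Math. Dokl. 36 (1988).

\bibitem[GLS]{GLS} C. Geiss, B. Leclerc, J. Schr\"oer, \emph{Semicanonical bases and preprojective algebras II: a multiplication formula}, Compos. Math. 143 (2007).

\bibitem[GKV]{GKV} V. Ginzburg, M. Kapranov, E. Vasserot, \emph{Langlands reciprocity for algebraic surfaces}, Math. Res. Lett. 2 (1995).

\bibitem[Gr]{Gr} J. A. Green, \emph{Hall algebras, hereditary algebras and quantum groups}, Invent. Math. 120 (1995).

\bibitem[HL]{HL} D. Halpern-Leistner, \emph{On the structure of instability in moduli theory}, arXiv:1411.0627.

\bibitem[Ha]{Ha} D. Happel, \emph{A characterization of hereditary categories with tilting object}, Invent. Math. 144 (2001).

\bibitem[K]{K} M. Kapranov, \emph{Eisenstein series and quantum affine algebras}, J. Math. Sci. 84 (1997).

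\bibitem[KPS]{KPS} T. Kinjo, H. Park, P. Safronov, \emph{Cohomological Hall algebras for 3-Calabi--Yau categories}, arXiv:2406.12838.

\bibitem[KS]{KS} M. Kontsevich, Y. Soibelman, \emph{Stability structures, motivic Donaldson--Thomas invariants and cluster transformations}, arXiv:0811.2435.

\bibitem[Lu]{Lu} G. Lusztig, \emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. 4 (1991).

\bibitem[N]{N} A. Negu\c t, \emph{Quantum loop groups for symmetric Cartan matrices}, arXiv:2207.05504.

\bibitem[PTVV]{PTVV} T. Pantev, B. To\"en, M. Vaqui\'e, G. Vezzosi, \emph{Shifted symplectic structures}, Publ. Math. IH\'ES 117 (2013).

\bibitem[R]{R} C. M. Ringel, \emph{Hall algebras and quantum groups}, Invent. Math. 101 (1990).

\bibitem[S]{S} O. Schiffmann, \emph{Noncommutative projective curves and quantum loop algebras}, Duke Math. J. 121 (2004).

\bibitem[VV]{VV} M. Varagnolo, E. Vasserot, \emph{K-theoretic Hall algebras, quantum groups and super quantum groups}, Selecta Math. 28 (2022).

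\bibitem[X]{X} J. Xiao, \emph{Drinfeld double and Ringel--Green theory of Hall algebras}, J. Algebra 190 (1997).

\end{thebibliography}

\end{document}
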